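\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\Keig}{\mathfrak{K}_{\mathrm{eig}}}
\newcommand{\Ksum}{\mathfrak{K}_{\Sigma}}
\newcommand{\Kheat}{\mathfrak{K}_{\mathrm{heat}}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\ct}{ct}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\arccosh}{arccosh}
\renewcommand{\Re}{\operatorname{Re}}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Optimal tunneling constants]{Optimal tunneling constants for the Laplacian under a lower curvature bound}
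\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(M,g)$ be a smooth, compact Riemannian manifold without boundary. The mass on a ball of a Laplace eigenfunction with eigenvalue $\lambda^2$, or of a sum of eigenfunctions with eigenvalues at most $\lambda^2$, is at least $ce^{-K\lambda}$ times its total mass. We study how the best exponent $K$ depends on the geometry. We show that it is controlled by the diameter and a lower bound for the sectional curvature alone, and for eigenfunctions we find the optimal bound. When $\sec\ge1$, a normalized eigenfunction vanishes to order at most $(1+o(1))\lambda$, and its norm on a ball of radius $r<\pi/2$ is at least
$$(\sin r)^{(1+o(1))\lambda}.$$
For sums, the optimal lower bound is $(\tan\frac r4)^{(2+o(1))\lambda}$, and only the round sphere attains it. In dimensions three and higher, a lower bound for the Ricci curvature does not control the exponent.
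\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a smooth, compact, connected Riemannian manifold without boundary, of dimension $n\ge2$, and let $\Delta$ be its negative semidefinite Laplacian. We call a real function $u\neq 0$ an eigenfunction of frequency $\lambda\ge0$ if $-\Delta u=\lambda^2u$. We write $E_{\le\lambda}$ for the span of the eigenfunctions of frequency at most $\lambda$.

Donnelly and Fefferman \cite{DF88} proved that the order of vanishing of an eigenfunction satisfies
\begin{equation}\label{e:DF}
\ord_x u\le C\lambda,\qquad x\in M,
\end{equation}
and that for every nonempty open set $\omega\subset M$ there are $C,K>0$ with
\begin{equation}\label{e:tunnel}
\|u\|_{L^2(M)}\le Ce^{K\lambda}\|u\|_{L^2(\omega)}.
\end{equation}
The Lebeau--Robbiano spectral inequality \cite{LR95,LZ98,JL99} states that \eqref{e:tunnel} holds, with other constants, for all $u\in E_{\le\lambda}$. Following Laurent and L\'eautaud \cite{LL21}, we let $\Keig(\omega)$ be the infimum of those $K>0$ for which \eqref{e:tunnel} holds, with some $C$, for all eigenfunctions. We let $\Ksum(\omega)$ be the same infimum for sums. Both are lengths, and $\Keig\le\Ksum$.

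The problem of understanding how these constants depend on the geometry is put forward in \cite[Section 1.2]{LL21}. It is shown there that $\Ksum(B(x_0,r))\le C(1+|\log r|)$, with $C$ depending on the metric, and that the logarithm is needed on spheres, on surfaces of revolution, and on the disk. For example, on the round sphere $\Sph^n$ the harmonics $\Re(x_1+ix_2)^\ell$ vanish to order $\ell\sim\lambda$ and give
\begin{equation}\label{e:sphere}
\Keig(B(x_0,r))\ge\log\frac1{\sin r},\qquad 0<r<\frac\pi2 .
\end{equation}
The upper bounds we know of use two-sided control of the geometry, and their constants are not sharp. The estimates of \cite{DF88}, and the more explicit ones of Mangoubi \cite{Man13}, involve both an upper and a lower bound for the sectional curvature. So does the uniform spectral inequality of Deleporte, Lagac\'e and Rouveyrol \cite{DLR26}. Under a lower Ricci bound, Rose and Tautenhahn \cite{RT23} obtain estimates at small energies, which do not bear on $\Keig$ or $\Ksum$.

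Our goal is to decide which curvature bound controls these constants for balls, and to find their largest possible values. For $\kappa\in\R$, let $\sn_\kappa$ solve $\sn_\kappa''+\kappa\sn_\kappa=0$ with $\sn_\kappa(0)=0$ and $\sn_\kappa'(0)=1$, and put $\ct_\kappa:=\sn_\kappa'/\sn_\kappa$. For $R>0$, define $R_\kappa:=R$ if $\kappa\le0$ and $R_\kappa:=\min(R,\frac{\pi}{2\sqrt\kappa})$ if $\kappa>0$. Set
$$
\mathcal A_\kappa(r,R):=\int_r^{R_\kappa}\Big(\frac{\sn_\kappa(R_\kappa)^2}{\sn_\kappa(\tau)^2}-1\Big)^{1/2}d\tau\qquad\text{for }0<r<R_\kappa,
$$
and $\mathcal A_\kappa(r,R):=0$ for $r\ge R_\kappa$. Finally, let $\mathcal M(n,\kappa,R)$ be the class of triples $(M,g,x_0)$, with $(M,g)$ as above, such that $\sec\ge\kappa$ and every point of $M$ is within distance $R$ of $x_0$.

\begin{thm}\label{t:eig}
For all $n\ge2$, $\kappa\in\R$ and $r,R>0$,
$$
\sup_{(M,g,x_0)\in\mathcal M(n,\kappa,R)}\Keig(B(x_0,r))=\mathcal A_\kappa(r,R).
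$$
\end{thm}

The answer does not depend on the dimension. No upper curvature bound, and no lower bound on the volume or the injectivity radius, is needed. For $0<r<\frac\pi2$ and $0<r<R$, respectively,
$$
\mathcal A_1(r,\pi)=\log\frac1{\sin r},\qquad \mathcal A_0(r,R)=R\arccosh\frac Rr-\sqrt{R^2-r^2}.
$$
Thus \eqref{e:sphere} is an equality, and no manifold with $\sec\ge1$ has a larger constant than the sphere. The second expression is the decay rate of the whispering gallery modes of a disk of radius $R$.

Letting $r\to0$, we obtain the best constant in \eqref{e:DF} at high frequency.

\begin{thm}\label{t:order}
Let $(M,g,x_0)\in\mathcal M(n,\kappa,R)$, let $u_j$ be eigenfunctions with frequencies $\lambda_j\to\infty$, and let $x_j\to x_0$. Then
$$
\limsup_{j\to\infty}\frac{\ord_{x_j}u_j}{\lambda_j}\le\sn_\kappa(R_\kappa).
$$
For every $n,\kappa,R$, no smaller number works for the whole class $\mathcal M(n,\kappa,R)$.
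\end{thm}

In particular, $\max_x\ord_xu\le(1+o(1))\lambda$ when $\sec\ge1$, and $\max_x\ord_xu\le(\diam M+o(1))\lambda$ when $\sec\ge0$.

Next, we turn to sums of eigenfunctions. We write $\kappa_-:=\max(-\kappa,0)$.

\begin{thm}\label{t:sum}
Let $x_0\in M$, let $R$ be the largest distance from $x_0$ to a point of $M$, and let $0<r<R$.
\begin{enumerate}
\item If $\sec\ge1$, then
$$
\Ksum(B(x_0,r))\le2\arccosh\frac{\sin(R/2)}{\sin(r/2)}\le2\log\cot\frac r4 .
$$
Moreover, $\Ksum(B(x_0,r))=2\log\cot\frac r4$ if and only if $(M,g)$ is the unit round sphere.
\item There is an absolute constant $C_0$ such that, if $\sec\ge\kappa$, then
$$
\Ksum(B(x_0,r))\le C_0\,e^{8R\sqrt{\kappa_-}}\,R\arccosh\frac Rr .
$$
\end{enumerate}
\end{thm}

On surfaces, a lower Ricci bound is the same as a lower sectional bound. In every other dimension it is not enough.

\begin{thm}\label{t:ricci}
Let $n\ge3$ and $A>0$. There are a metric on $\Sph^n$ with $\Ric>0$ and diameter at most $3\pi$, and a point $x_0$, such that $\Keig(B(x_0,\frac12))\ge A$ and $\ord_{x_0}u_j\ge A\lambda_j$ for a sequence of eigenfunctions with $\lambda_j\to\infty$.
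\end{thm}

These results apply to the cost of controlling the heat equation in short time. Let $\Kheat(\omega)$ be the infimum of those $K>0$ for which there is $C$ such that
$$
\|e^{T\Delta}u\|^2_{L^2(M)}\le Ce^{2K/T}\int_0^T\|e^{t\Delta}u\|^2_{L^2(\omega)}\,dt,\qquad T>0,\ u\in L^2(M).
$$
With $R$ as in Theorem~\ref{t:sum}, Miller \cite{Mil04} proved that $\Kheat(B(x_0,r))\ge\frac14(R-r)^2$ and conjectured equality. This was disproved in \cite{LL21}. It is known that
$$
\tfrac14\Keig(\omega)^2\le\Kheat(\omega)\le4\Ksum(\omega)^2,
$$
see \cite[Corollary 1]{Mil10} and \cite[Section 1.2]{LL21}. Hence Theorem~\ref{t:sum} has the following consequence.

\begin{cor}\label{c:heat}
If $\sec\ge0$, then
$$
\tfrac14(R-r)^2\le\Kheat(B(x_0,r))\le4C_0^2R^2\Big(\arccosh\frac Rr\Big)^2 .
$$
If $\sec\ge1$, then $\Kheat(B(x_0,r))\le16\big(\log\cot\frac r4\big)^2$.
\end{cor}

By Theorem~\ref{t:eig} the factor $\log^2(R/r)$ cannot be improved as $r\to0$. By Theorem~\ref{t:ricci} no such bound holds under $\Ric\ge0$ when $n\ge3$.

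We stress that all of these statements concern exponents. The prefactor $C$ in \eqref{e:tunnel} and the rate of convergence in Theorem~\ref{t:order} depend on the metric, and we claim no uniformity for them. We also do not determine the best constant in Theorem~\ref{t:sum}(2).

\subsection{Comments on the proof}
The usual proofs of \eqref{e:tunnel} propagate smallness along a chain of balls and lose a constant factor in the exponent at each step. Instead, we pass to the limit first and study the profile $\varphi=\lim\lambda^{-1}\log|u|$, defined through local $L^2$ norms. The local Carleman estimate of H\"ormander \cite{Hor63} says exactly that $\varphi$ is a viscosity subsolution of a degenerate elliptic equation. The constants in that estimate, which depend on many derivatives of $g$, disappear in the limit. It then suffices to compare $\varphi$ with a function of the distance to $x_0$. This uses only an upper bound for the Hessian of the distance, and Calabi's argument \cite{Cal58} carries that bound across the cut locus.

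Logarithmic limits of this kind are classical in function theory. They have recently been combined with Carleman estimates to study nodal sets in two dimensions; see \cite{pLap26} and the references there. For sums we use the harmonic extension to $M\times\R$, as in \cite{LZ98,JL99}. The comparison function is then the Green function of the trigonometric Remez problem (see \cite{TY20}). The new point is that this planar harmonic function remains a supersolution in the other $n-1$ directions (Lemma~\ref{l:barrier}). The lower bounds come from Agmon estimates \cite{Agm82} on rotationally symmetric manifolds, as in \cite{LL21}.

\subsection{Organization of the paper}
Section~\ref{s:profile} introduces profiles and proves the subsolution property. Section~\ref{s:eig} treats a single eigenfunction, and Section~\ref{s:sum} treats sums. Section~\ref{s:examples} constructs the examples. The four theorems are deduced in Section~\ref{s:proofs}.

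\section{Exponential Profiles and Carleman Estimates}\label{s:profile}

In this section $X$ is a Riemannian manifold of dimension at least two. Given $h_j\to0^+$ and $u_j\in L^2_{\mathrm{loc}}(X)$, we define the \emph{profile} of the sequence by
$$
\varphi(y):=\inf_{\eps>0}\ \limsup_{j\to\infty}\ h_j\log\|u_j\|_{L^2(B(y,\eps))}.
$$
In all of our applications $\varphi<+\infty$, while the value $-\infty$ is allowed. The function $\varphi$ is upper semicontinuous. If $Y\subset X$ is compact and $\psi$ is continuous, then covering $Y$ by finitely many small balls gives
\begin{equation}\label{e:cover}
\limsup_{j\to\infty}h_j\log\|e^{-\psi/h_j}u_j\|_{L^2(Y)}\le\max_Y(\varphi-\psi).
\end{equation}

\begin{lem}\label{l:touch}
Let $E\in\{0,1\}$ and suppose that $(h_j^2\Delta+E)u_j=0$ on $X$. Let $\psi$ be $C^2$ near $y$ with $\nabla\psi(y)\ne0$, and put $N=\nabla\psi/|\nabla\psi|$. If $\varphi(y)>-\infty$ and $\varphi-\psi$ has a local maximum at $y$, then there is a unit vector $e\perp N$ at $y$ such that
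\begin{equation}\label{e:sub}
|\nabla\psi|^2\Hess\psi(N,N)+(E+|\nabla\psi|^2)\Hess\psi(e,e)\ge0 .
\end{equation}
\end{lem}

\begin{proof}
Suppose that the left side of \eqref{e:sub} is negative for every such $e$. Replace $\psi$ by a smooth function with the same value and gradient at $y$, whose Hessian at $y$ is larger by a small positive multiple of the metric. The negativity persists, and the local maximum becomes strict.

Write $e^{-\psi/h}(-h^2\Delta-E)e^{\psi/h}=A+iB$ with $A$ and $B$ symmetric. Their semiclassical principal symbols are
$$
a=|\xi|^2-|\nabla\psi|^2-E,\qquad b=-2\langle\xi,\nabla\psi\rangle,
$$
and $\{a,b\}=-4\big(\Hess\psi(\nabla\psi,\nabla\psi)+\Hess\psi(\xi,\xi)\big)$. By assumption, $\{a,b\}>0$ on $\{a=b=0\}$ over $y$. Thus, for some $\mu,c>0$, we have $\mu(a^2+b^2)+\{a,b\}\ge c\langle\xi\rangle^4$ over a neighborhood of $y$. Since
$$
\|(A+iB)v\|^2=\|Av\|^2+\|Bv\|^2+\langle i[A,B]v,v\rangle,
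$$
G\aa rding's inequality gives the Carleman estimate (see \cite[Chapter VIII]{Hor63} or \cite[Section 7.2]{Zwo12})
\begin{equation}\label{e:carleman}
h^{1/2}\|e^{-\psi/h}w\|_{L^2}\le C\|e^{-\psi/h}(h^2\Delta+E)w\|_{L^2},\qquad w\in C_c^\infty(W),
\end{equation}
for small $h$, where $W$ is a small ball about $y$. We shrink $W$ so that $\varphi-\psi<(\varphi-\psi)(y)$ on $W\setminus\{y\}$.

Apply \eqref{e:carleman} to $w=\chi u_j$, where $\chi\in C_c^\infty(W)$ equals $1$ near $y$. Let $Y\subset W\setminus\{y\}$ be a compact neighborhood of the support of $\nabla\chi$. Multiply the equation by $\chi_1^2e^{-2\psi/h_j}u_j$, where $\chi_1$ is supported in $Y$ and equals $1$ on the support of $\nabla\chi$, and integrate by parts. This bounds the weighted norm of $\chi_1h_j\nabla u_j$ by that of $u_j$ on $Y$. Therefore
$$
h_j^{1/2}\|e^{-\psi/h_j}\chi u_j\|_{L^2}\le C\|e^{-\psi/h_j}[h_j^2\Delta,\chi]u_j\|_{L^2}\le C'\|e^{-\psi/h_j}u_j\|_{L^2(Y)}.
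$$
By \eqref{e:cover} and the definition of $\varphi$, this implies $(\varphi-\psi)(y)\le\max_Y(\varphi-\psi)$, a contradiction.
\end{proof}

From now on we fix $x_0\in M$, write $d$ for the distance to $x_0$, and put $B_r:=B(x_0,r)$. Curvature enters the upper bounds only through the following standard fact; see \cite{Cal58} and \cite{Pet16}.

\begin{lem}\label{l:calabi}
Suppose that $\sec\ge\kappa$, and let $y\ne x_0$ and $0<\delta<d(y)$. There is a smooth function $d_\delta$ near $y$ such that $d_\delta\ge d$, $d_\delta(y)=d(y)$, $|\nabla d_\delta|=1$, and, at $y$,
$$
\Hess d_\delta(\nabla d_\delta,\cdot)=0,\qquad\Hess d_\delta(e,e)\le\ct_\kappa(d(y)-\delta)\quad\text{for all unit }e\perp\nabla d_\delta .
$$
\end{lem}

\begin{proof}
Let $c$ be a unit speed minimizing geodesic from $x_0$ to $y$, and let $d_\delta$ be $\delta$ plus the distance to $c(\delta)$. The point $y$ is not in the cut locus of $c(\delta)$, so $d_\delta$ is smooth near $y$. The claims follow from the triangle inequality and the Hessian comparison theorem.
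\end{proof}

We will also use the following reduction. By unique continuation, $\|\cdot\|_{L^2(B_r)}$ is a norm on each of the finite dimensional spaces $E_{\le\lambda}$. Hence, if $0<K<\Keig(B_r)$, there are eigenfunctions $u_j$ of frequency $\lambda_j\to\infty$ with
\begin{equation}\label{e:sequence}
\|u_j\|_{L^2(M)}=1,\qquad\|u_j\|_{L^2(B_r)}\le e^{-K\lambda_j}.
\end{equation}
If $0<K<\Ksum(B_r)$, the same holds with $u_j\in E_{\le\lambda_j}$. In both cases we take $h_j=\lambda_j^{-1}$.

\section{Analysis of a Single Eigenfunction}\label{s:eig}

The goal of this section is to prove the upper bound in Theorem~\ref{t:eig}, and to relate the order of vanishing at a point to the mass on balls of fixed radius.

\begin{prop}\label{p:eig}
If $(M,g,x_0)\in\mathcal M(n,\kappa,R)$, then $\Keig(B_r)\le\mathcal A_\kappa(r,R)$.
\end{prop}

\begin{proof}
Since $\mathcal A_\kappa(r,R)$ is nondecreasing in $R$, we may assume that $R=\max d$ and $r<R$. In particular, $R\le\pi/\sqrt\kappa$ if $\kappa>0$. Let $K>0$ and $u_j$ be as in \eqref{e:sequence}. Their profile satisfies $\varphi\le0$, and $\varphi\le-K$ on $B_r$. By \eqref{e:cover} there is $y_0$ with $\varphi(y_0)=0$, and necessarily $d(y_0)\ge r$.

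Define $Q(\tau):=\sn_\kappa(R_\kappa)/\sn_\kappa(\tau)$ for $0<\tau\le R_\kappa$, and $Q(\tau):=1$ for $R_\kappa\le\tau\le R$. If $R_\kappa<R$, then $\ct_\kappa$ vanishes at $R_\kappa$ and is negative beyond it. So in all cases $Q$ is $C^1$ on $(0,R]$, $Q\ge1$, and $Q'/Q+\ct_\kappa\le0$. For $\eps>0$, define $p>0$ by
$$
1+p(\tau)^2=(1+\eps e^{-\tau})\,Q(\tau)^2 .
$$
Then $p$ is $C^1$ and
\begin{equation}\label{e:ode}
pp'+(1+p^2)\ct_\kappa<0\qquad\text{on }(0,R],
\end{equation}
where $\ct_\kappa(\pi/\sqrt\kappa)$ is read as $-\infty$. Let $\Theta$ be a primitive of $p$, extended slightly beyond $R$ as an increasing $C^2$ function.

Fix $0<\varrho<r$. The upper semicontinuous function $\varphi-\Theta(d)$ attains its maximum over $\{d\ge\varrho\}$ at some point $y$, and the maximum is at least $-\Theta(d(y_0))\ge-\Theta(R)$. We claim that $d(y)=\varrho$. Otherwise, let $\psi=\Theta(d_\delta)$ with $d_\delta$ from Lemma~\ref{l:calabi}. Since $\Theta$ is increasing, $\varphi-\psi$ has a local maximum at $y$. For every unit $e\perp\nabla d_\delta$, the left side of \eqref{e:sub} with $E=1$ is at most
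$$
p\,\big(pp'+(1+p^2)\ct_\kappa(d(y)-\delta)\big),
$$
with $p$ and $p'$ evaluated at $d(y)$. By \eqref{e:ode} this is negative for small $\delta$, contradicting Lemma~\ref{l:touch}.

It follows that $-\Theta(R)\le-K-\Theta(\varrho)$, that is, $K\le\int_\varrho^Rp\,d\tau$. Sending $\eps\to0$ and $\varrho\to r$ gives $K\le\int_r^R(Q^2-1)^{1/2}d\tau=\mathcal A_\kappa(r,R)$.
\end{proof}

The next lemma is a standard consequence of the frequency function, in the spirit of \cite{Lin91}. We include the proof because we need the exponent of $r$ to be exactly the order of vanishing.

\begin{lem}\label{l:order}
There is $C>0$, depending on $(M,g)$, with the following property. If $u$ is an $L^2$-normalized eigenfunction of frequency $\lambda$ and $m=\ord_xu$, then
$$
\|u\|_{L^2(B(x,2r))}\le Cr^{-1/2}e^{C\lambda}(Cr)^m,\qquad0<r<C^{-1}.
$$
\end{lem}

\begin{proof}
The function $U=e^{\lambda t}u$ is harmonic on $M\times\R$ and vanishes to order $m$ at $(x,0)$. Let $\mathbf B_\varrho$ be the ball of radius $\varrho$ about this point, and set
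$$
H(\varrho)=\varrho^{-n}\int_{\partial\mathbf B_\varrho}U^2,\qquad\mathcal N(\varrho)=\varrho\int_{\mathbf B_\varrho}|\nabla U|^2\Big/\int_{\partial\mathbf B_\varrho}U^2 .
$$
By Garofalo and Lin \cite{GL86}, there are $\varrho_0,C_1>0$, depending only on $(M,g)$, such that on $(0,\varrho_0]$ the function $e^{C_1\varrho}\mathcal N(\varrho)$ is nondecreasing and $|(\log H)'-2\mathcal N/\varrho|\le C_1$. The leading Taylor term of $U$ is a harmonic polynomial of degree $m$, so $\mathcal N(0^+)=m$. Hence $\mathcal N(\varrho)\ge m(1-C_1\varrho)$.

Choose $\varrho_1\in[\varrho_0/2,\varrho_0]$ with $H(\varrho_1)\le Ce^{2\lambda\varrho_0}$. Integrating $(\log H)'$ from $\varrho$ to $\varrho_1$ gives $H(\varrho)\le Ce^{2\lambda\varrho_0}(C\varrho)^{2m}$ for $\varrho\le\varrho_0/2$. Now integrate over $0<\varrho<3r$ and use $\|U\|^2_{L^2(\mathbf B_{3r})}\ge r\|u\|^2_{L^2(B(x,2r))}$.
\end{proof}

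\section{Analysis of Sums of Eigenfunctions}\label{s:sum}

Throughout this section, $R=\max d$ and $0<r<R$, and $K>0$ and $u_j\in E_{\le\lambda_j}$ satisfy \eqref{e:sequence}. We let $\varphi$ be the profile on $M\times\R$ of the harmonic functions
$$
U_j(\cdot,t):=\cosh(t\sqrt{-\Delta})\,u_j .
$$
We first record what is known about $\varphi$, then construct a barrier, and finally compare the two.

\subsection{The profile of the harmonic extension}

\begin{lem}\label{l:data}
We have $\varphi(y,t)\le|t|$ and $\max_M\varphi(\cdot,0)=0$. Moreover, $\varphi\le-K$ on $B_r\times\{0\}$.
\end{lem}

\begin{proof}
Since $1\le\|U_j(\cdot,t)\|_{L^2(M)}\le e^{\lambda_j|t|}$, we have $\varphi\le|t|$. By \eqref{e:cover}, the maximum of $\varphi$ over $M\times[-\eps,\eps]$ is nonnegative for every $\eps>0$. Upper semicontinuity gives the second claim.

Let $y\in B_r$, and let $\chi\in C_c^\infty(B_r;[0,1])$ equal $1$ near $y$. Define
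$$
W_j(\cdot,t):=\tfrac12\sgn(t)\,e^{-|t|\sqrt{-\Delta}}(\chi u_j),\qquad V_j:=\mathbf 1_{\{t>0\}}U_j-W_j .
$$
Then $\|W_j(\cdot,t)\|_{L^2(M)}\le e^{-K\lambda_j}$, and $V_j$ is harmonic for $t\ne0$. Across $t=0$, the jump of $V_j$ is $(1-\chi)u_j$ and the jump of $\partial_tV_j$ is zero. Hence $V_j$ is harmonic on a neighborhood of $(y,0)$ that does not depend on $j$. Its profile $\tilde\varphi$ is bounded above there, and $\tilde\varphi\le-K$ for $t<0$. Since $U_j$ is even in $t$, we have $\varphi(y,0)\le\max(\tilde\varphi(y,0),-K)$. It therefore suffices to show that $\tilde\varphi(y,0)\le-K$.

Suppose that $\tilde\varphi(y,0)>-K+\eta$ for some $\eta>0$. Let $\mathbf B$ be a small closed ball about $(y,0)$, and put
$$
\theta(z,t):=t+\operatorname{dist}(y,z)^2,\qquad\psi:=A(1-e^{-\mu\theta}).
$$
Then $\nabla\theta\ne0$ and $\Hess\psi=A\mu e^{-\mu\theta}(\Hess\theta-\mu\,d\theta\otimes d\theta)$. We fix $\mu$ so large that, for every $A>0$, inequality \eqref{e:sub} with $E=0$ fails at each point of $\mathbf B$ and for each $e$. On $\partial\mathbf B\cap\{t\ge0\}$ the function $\theta$ has a positive minimum, so we can fix $A$ with $\tilde\varphi-\psi\le-K$ there. Finally, we choose $\delta>0$ so that $\psi\ge-\eta$ on $Y:=\mathbf B\cap\{t\ge-\delta\}$.

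Now $\tilde\varphi-\psi\le-K+\eta$ on all of $\partial Y$, while $(\tilde\varphi-\psi)(y,0)>-K+\eta$. So $\tilde\varphi-\psi$ has an interior maximum in $Y$, contradicting Lemma~\ref{l:touch}.
\end{proof}

\subsection{The barrier}
Fix $0<\varrho<\pi$ and put $s:=\sin(\varrho/2)$. On the strip $\{w=\tau+it:|\tau|<\pi\}$, define
$$
\Psi(\tau,t):=2\Re\arccosh\frac{\sin(w/2)}{s},
$$
where $\Re\arccosh\ge0$ is the Green function of the complement of $[-1,1]$ with pole at infinity. The function $\Psi$ is continuous and even in $\tau$. It vanishes on the segment $I:=[-\varrho,\varrho]\times\{0\}$, it is positive and harmonic off $I$, and $\Psi=|t|+O(1)$. For $\varrho\le\tau<\pi$,
\begin{equation}\label{e:axis}
\Psi(\tau,0)=2\arccosh\frac{\sin(\tau/2)}{\sin(\varrho/2)} .
\end{equation}
We write $\Psi_{NN}$ for the Euclidean second derivative of $\Psi$ in the direction of its unit gradient, and we set
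\begin{equation}\label{e:gamma}
\gamma(\sigma):=\min\Big(2se^{\sigma/2},\frac4{se^{\sigma/2}}\Big),\qquad\text{so that}\qquad\int_0^\infty\gamma(\sigma)\,d\sigma\le8\sqrt2<12 .
\end{equation}

\begin{lem}\label{l:barrier}
The function $\Psi$ has no critical points off $I$. At points off $I$ with $0<\tau<\pi$,
\begin{equation}\label{e:barrier}
\Psi_\tau>0,\qquad\Psi_{NN}+\cot\tau\,\Psi_\tau<0 .
\end{equation}
If in addition $\tau\le\pi/2$, then $\Psi_\tau\le\gamma(\Psi)|\nabla\Psi|^2$.
\end{lem}

\begin{proof}
Locally $\Psi=\Re F$ with $F$ holomorphic. Put $z=\tan(w/2)$ and $b=\tan(\varrho/2)$. Then
$$
Z:=\frac1{F'}=\frac{\sqrt{\sin^2(w/2)-s^2}}{\cos(w/2)}=\frac sb\sqrt{z^2-b^2},
$$
where the last root is the branch on $\mathbb C\setminus[-b,b]$ that is positive for $z>b$. This is finite off $I$, so $F'\ne0$. Since the unit gradient of $\Psi$ is $\overline{F'}/|F'|$, we have
\begin{equation}\label{e:derivs}
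|\nabla\Psi|=|F'|,\qquad\Psi_\tau=|F'|^2\Re Z,\qquad\Psi_{NN}=|F'|^2\Re\frac{F''}{(F')^2}=-|F'|^2\Re Z' .
\end{equation}
We also have
\begin{equation}\label{e:tan}
\Re z=\frac{\sin\tau}{\cosh t+\cos\tau},\qquad\cot\tau=\frac{1-|z|^2}{2\Re z}.
\end{equation}

Let $0<\tau<\pi$. Then $\Re z>0$, so $z=b\cosh\zeta$ with $\zeta=\alpha+i\vartheta$, $\alpha>0$ and $|\vartheta|<\pi/2$. In this variable $Z=s\sinh\zeta$, and therefore
\begin{equation}\label{e:ReZ}
\Re Z=\tfrac sb\tanh\alpha\,\Re z\in(0,\Re z).
\end{equation}
This proves that $\Psi_\tau>0$. Using $dz/dw=(1+z^2)/2$, we find
$$
Z'=\frac s{2b}\coth\zeta\,(1+z^2)=\frac s{2b}\Big((1+b^2)\coth\zeta+b^2\sinh\zeta\cosh\zeta\Big).
$$
Write $\Gamma=\cosh^2\alpha$ and $D=|\sinh\zeta|^2=\Gamma-\cos^2\vartheta$, and note that $|\cosh\zeta|^2=\Gamma-\sin^2\vartheta$. Then
\begin{align*}
\Re Z'&=\frac s{2b}\tanh\alpha\,\Big((1+b^2)\frac\Gamma D+b^2\Gamma\cos2\vartheta\Big),\\
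\cot\tau\,\Re Z&=\frac s{2b}\tanh\alpha\,\Big(1-b^2(\Gamma-\sin^2\vartheta)\Big).
\end{align*}
Subtracting,
$$
\Re Z'-\cot\tau\,\Re Z=\frac s{2b}\tanh\alpha\,\cos^2\vartheta\,\Big(\frac{1+b^2}D+b^2(1+2\Gamma)\Big)>0 .
$$
By \eqref{e:derivs}, this is the second inequality in \eqref{e:barrier}.

Now let $\tau\le\pi/2$, and put $a=|\sin(w/2)|$ and $q=se^{\Psi/2}$. Then $\sin\tau\le2a$ and $\cosh t\ge\max(1,2a^2)$. By \eqref{e:tan} and \eqref{e:ReZ}, it follows that $\Re Z\le\min(1,2a,1/a)$. On the other hand, $a=s|\cosh(F/2)|$ lies between $s\sinh(\Psi/2)$ and $s\cosh(\Psi/2)$. Thus $a\le q$, and $a\ge q/4$ when $q\ge2$. Hence $\Re Z\le\min(2q,4/q)=\gamma(\Psi)$, and the last claim follows from \eqref{e:derivs}.
\end{proof}

\subsection{Comparison with the barrier}

\begin{prop}\label{p:sum}
Suppose that $R<\pi$ and $\sec\ge\kappa$ with $\kappa\le1$. Let $\beta\ge0$ satisfy $\ct_\kappa\le\cot+\beta$ on $(0,R]$, and assume that either $\beta=0$ or $R\le\pi/2$. Then
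$$
K\le2e^{12\beta}\arccosh\frac{\sin(R/2)}{\sin(r/2)} .
$$
\end{prop}

\begin{proof}
Fix $0<\varrho<r$ and $\eps>0$, and let $\Psi$ and $\gamma$ be as above. Define $G\in C^2([0,\infty))$ by
$$
G(0)=0,\qquad G'(\sigma)=(1+\eps)\exp\int_\sigma^\infty\big(\beta\gamma(\sigma')+\eps e^{-\sigma'}\big)\,d\sigma' .
$$
By \eqref{e:gamma},
\begin{equation}\label{e:G}
1+\eps\le G'\le(1+\eps)e^{12\beta+\eps},\qquad G''+\beta\gamma G'<0 .
\end{equation}
By Lemma~\ref{l:data}, the function $\varphi-G(\Psi(d,t))$ tends to $-\infty$ as $|t|\to\infty$ and is finite somewhere. It therefore attains a finite maximum at some point $(y,t_0)\in M\times\R$. We claim that $(d(y),t_0)\in I$. Suppose not.

If $y=x_0$, then $t_0\ne0$. Since $\Psi$ is even in $\tau$, the function $\psi=G(\Psi(d,t))$ is $C^2$ near $(x_0,t_0)$, and $N=\pm\partial_t$ there. For every unit $e\perp N$,
$$
\Hess\psi(N,N)+\Hess\psi(e,e)=G''|\nabla\Psi|^2+G'(\Psi_{tt}+\Psi_{\tau\tau})=G''|\nabla\Psi|^2<0 .
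$$
This contradicts Lemma~\ref{l:touch} with $E=0$.

If $y\ne x_0$, let $\psi=G(\Psi(d_\delta,t))$ with $d_\delta$ from Lemma~\ref{l:calabi}. Since $\Psi_\tau>0$, the function $\varphi-\psi$ has a local maximum at $(y,t_0)$. Let $\Pi$ be the plane spanned by $\nabla d_\delta$ and $\partial_t$. The Hessian of $\Psi(d_\delta,t)$ is the direct sum of the Euclidean Hessian of $\Psi$ on $\Pi$ and of $\Psi_\tau\Hess d_\delta$ on $\Pi^\perp$. A unit vector $e\perp N$ has the form $e=\cos\theta\,e_1+\sin\theta\,e_2$, with unit vectors $e_1\in\Pi\cap N^\perp$ and $e_2\in\Pi^\perp$. Since $\Psi$ is harmonic,
$$
\Hess\psi(N,N)+\Hess\psi(e,e)\le G''|\nabla\Psi|^2+G'\sin^2\theta\,\big(\Psi_{NN}+\ct_\kappa(d(y)-\delta)\Psi_\tau\big).
$$
For small $\delta$, the last bracket is at most $\beta\Psi_\tau$ by \eqref{e:barrier}, and $\beta\Psi_\tau\le\beta\gamma(\Psi)|\nabla\Psi|^2$ by Lemma~\ref{l:barrier}. By \eqref{e:G}, the right side is negative. This again contradicts Lemma~\ref{l:touch}, and the claim follows.

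Thus $t_0=0$ and $y\in B_r$, so Lemma~\ref{l:data} gives $\varphi\le-K+G(\Psi(d,t))$ on $M\times\R$. Evaluating at a point $(y_0,0)$ where $\varphi=0$, we obtain
$$
K\le G(\Psi(R,0))\le(1+\eps)e^{12\beta+\eps}\Psi(R,0).
$$
We conclude by using \eqref{e:axis} and sending $\eps\to0$ and $\varrho\to r$.
\end{proof}

\section{Examples with Rotational Symmetry}\label{s:examples}

In both families of examples below, $M$ has an open subset of full measure of the form $(0,L)\times\Sph^m\times\Sph^k$, with $m\ge1$, on which
\begin{equation}\label{e:warped}
g=d\tau^2+f(\tau)^2g_{\Sph^m}+b(\tau)^2g_{\Sph^k}.
\end{equation}
The last factor is absent in the first family. The rotations of the factors extend to isometries of $M$, and $f$ is nondecreasing. The sphere $\Sph^m$ collapses smoothly at $\tau=0$, and $x_0$ is a point with $\tau=0$.

\begin{lem}\label{l:agmon}
In this setting there are eigenfunctions $u_\ell$ with $\ord_{x_0}u_\ell\ge\ell$ and $\ell/\lambda_\ell\to f(L)$ as $\ell\to\infty$. Moreover, for $0<r<L$,
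$$
\Keig(B_r)\ge\int_r^L\Big(\frac{f(L)^2}{f(\tau)^2}-1\Big)^{1/2}d\tau .
$$
\end{lem}

\begin{proof}
Let $Y_\ell$ be a spherical harmonic of degree $\ell$ on $\Sph^m$. By symmetry, the functions of the form $w(\tau)Y_\ell$ make up a closed invariant subspace for $\Delta$. Let $u_\ell$ be a normalized eigenfunction with the lowest eigenvalue in this subspace. The Rayleigh quotient is at least $\ell^2/f(L)^2$, and testing with $w$ supported near $L$ gives $\ell/\lambda_\ell\to f(L)$. Polynomials of degree less than $\ell$ in normal coordinates at $x_0$ have no component of type $Y_\ell$, so $\ord_{x_0}u_\ell\ge\ell$.

For the second claim we may assume that $f(r)<f(L)$. Fix $c$ with $f(r)<c<f(L)$, and set
$$
\Phi(\tau):=\int_{\max(\tau,r)}^L\Big(\frac{c^2}{f^2}-1\Big)_+^{1/2}d\tau' .
$$
Multiplying the eigenvalue equation by $e^{2\lambda_\ell\Phi}u_\ell$ and integrating gives
$$
\int_M|\nabla(e^{\lambda_\ell\Phi}u_\ell)|^2=\lambda_\ell^2\int_M(1+\Phi'^2)e^{2\lambda_\ell\Phi}u_\ell^2 .
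$$
Keeping only the derivatives along $\Sph^m$ on the left, we obtain
$$
\int_M\Big(\frac{\ell^2}{\lambda_\ell^2f^2}-1-\Phi'^2\Big)e^{2\lambda_\ell\Phi}u_\ell^2\le0 .
$$
On $\{f\le c\}$, the bracket is at least $(\ell^2\lambda_\ell^{-2}-c^2)/f^2$, which is bounded below by a positive constant for large $\ell$. On $\{f>c\}$, we have $\Phi=0$ and the bracket is at least $-1$. Since $B_r\subset\{\tau<r\}$, it follows that $\|u_\ell\|_{L^2(B_r)}\le Ce^{-\lambda_\ell\Phi(r)}$. Now let $c\to f(L)$.
\end{proof}

\subsection{Projective spaces}

\begin{prop}\label{p:RP}
Let $n\ge2$, $\kappa\in\R$, $R>0$ and $0<\delta<R_\kappa$. There is a metric of the form \eqref{e:warped} on $\mathbb{RP}^n$, with $m=n-1$ and $L=R_\kappa$, such that $(\mathbb{RP}^n,g,x_0)\in\mathcal M(n,\kappa,R)$ and $f=\sn_\kappa$ on $[0,L-\delta]$.
\end{prop}

\begin{proof}
If $\kappa>0$ and $L=\pi/(2\sqrt\kappa)$, we take the metric of constant curvature. Otherwise $\sn_\kappa'>0$ on $[0,L]$. Let $\eta\ge0$ be smooth, even about $L$, supported in $[L-\delta,L+\delta]$, and nondecreasing on $[0,L]$, with $\eta(L)>0$. For $\mu\ge0$, solve
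$$
f''+(\kappa+\mu\eta)f=0,\qquad f(0)=0,\quad f'(0)=1 .
$$
The Pr\"ufer angle $\arg(f'+if)$ at $L$ is continuous in $\mu$. It is less than $\pi/2$ for $\mu=0$ and tends to infinity with $\mu$. Choose $\mu$ for which it equals $\pi/2$. Then $f>0$ on $(0,L]$ and $f'(L)=0$, so $f$ is even about $L$. Hence $d\tau^2+f^2g_{\Sph^{n-1}}$, for $0\le\tau\le2L$, is a smooth metric on $\Sph^n$ that descends to $\mathbb{RP}^n$. Every point of the quotient is within distance $L$ of $x_0$.

Since $\kappa+\mu\eta$ is nondecreasing on $[0,L]$, the function $f'$ is first nondecreasing and then nonincreasing there. Thus $f'\ge0$ on $[0,L]$, and so $(f'^2+\kappa f^2)'=-2\mu\eta ff'\le0$. We conclude that $-f''/f\ge\kappa$ and $(1-f'^2)/f^2\ge\kappa$. Every sectional curvature is a convex combination of these two numbers.
\end{proof}

\subsection{Spheres of positive Ricci curvature}
The next family is written in the same form as the Riemannian Schwarzschild metric.

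\begin{prop}\label{p:ricci}
Let $n\ge3$ and $k=n-2$. For small $\eps>0$, put
$$
V(\rho)=\frac12\log\frac{1+\eps^2}{\rho^2+\eps^2},\qquad a=2(1+\eps^2),\qquad g_\eps=\frac{d\rho^2}V+a^2V\,g_{\Sph^1}+\frac{\rho^2}{V(0)}\,g_{\Sph^k},
$$
where $0<\rho<1$. Then $g_\eps$ extends to a smooth metric on $\Sph^n$ with $\Ric>0$ and diameter at most $3\pi$.
\end{prop}

\begin{proof}
With $\tau=\int_\rho^1V^{-1/2}$, the metric has the form \eqref{e:warped}, where $m=1$, $f=a\sqrt V$ and $b=\rho/\sqrt{V(0)}$. The function $\rho(\tau)$ solves $\rho_{\tau\tau}=V'(\rho)/2$, and $V$ is even. Hence $\rho$ is even about $\tau=0$ and odd about $\tau=L$, while $f=-a\rho_\tau$ has the opposite parities. Also $f_\tau(0)=-aV'(1)/2=1$ and $b_\tau(L)=-1$. These are the conditions for smoothness on the join $\Sph^1*\Sph^k=\Sph^n$.

The Ricci tensor is diagonal. By the formulas for doubly warped products \cite{Pet16}, its eigenvalue along $\partial_\tau$ and along $\Sph^1$ is
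$$
-\frac12\Big(V''+\frac k\rho V'\Big)=\frac{\eps^2}{(\rho^2+\eps^2)^2}+\frac{k-1}{2(\rho^2+\eps^2)},
$$
and its eigenvalue along $\Sph^k$ is
$$
-\frac{V'}\rho+(k-1)\frac{V(0)-V}{\rho^2}\ge\frac1{\rho^2+\eps^2}.
$$
Both are positive. Finally, $V\ge(1-\rho^2)/4$ for $\eps\le1$, so $L\le\pi$. Every point is within distance $L$ of the sphere $\{\tau=0\}$, whose radius $V(0)^{-1/2}$ is at most $1$ for small $\eps$. This gives the bound on the diameter.
\end{proof}

\section{Proof of the Main Results}\label{s:proofs}

\subsection{Proof of Theorem~\ref{t:eig}}
The upper bound is Proposition~\ref{p:eig}. For the lower bound we may assume that $r<R_\kappa$. The metrics of Proposition~\ref{p:RP} satisfy $f(L)\ge\sn_\kappa(R_\kappa-\delta)$. For small $\delta$, Lemma~\ref{l:agmon} therefore gives $\Keig(B_r)\ge\mathcal A_\kappa(r,R_\kappa-\delta)$. The right side tends to $\mathcal A_\kappa(r,R)$ as $\delta\to0$.\qed

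\subsection{Proof of Theorem~\ref{t:order}}
Suppose that $\ord_{x_j}u_j\ge c\lambda_j$ along a subsequence, with $c>0$. For fixed small $r$ and large $j$, we have $B_r\subset B(x_j,2r)$. Lemma~\ref{l:order} and Proposition~\ref{p:eig} then give
$$
c\log\frac1{Cr}-C\le\Keig(B_r)\le\int_r^{R_\kappa}\frac{\sn_\kappa(R_\kappa)}{\sn_\kappa(\tau)}\,d\tau=\sn_\kappa(R_\kappa)\log\frac1r+O(1).
$$
Letting $r\to0$, we obtain $c\le\sn_\kappa(R_\kappa)$. For the metrics of Proposition~\ref{p:RP}, Lemma~\ref{l:agmon} provides eigenfunctions with $\liminf\ord_{x_0}u_\ell/\lambda_\ell\ge\sn_\kappa(R_\kappa-\delta)$. Hence the constant is optimal.\qed

\subsection{Proof of Theorem~\ref{t:sum}}
Replacing $g$ by $c^2g$ multiplies $r$, $R$ and $\Ksum$ by $c$.

Suppose that $\sec\ge1$, so that $R\le\pi$. For $c<1$, the metric $c^2g$ has $\sec\ge1$, and $cR<\pi$. Proposition~\ref{p:sum}, with $\kappa=1$ and $\beta=0$, gives
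$$
c\,\Ksum(B_r)\le2\arccosh\frac{\sin(cR/2)}{\sin(cr/2)} .
$$
Letting $c\to1$ proves the first inequality in (1). The second follows from $\arccosh(1/\sin\frac r2)=\log\cot\frac r4$, and it is strict unless $R=\pi$. If $R=\pi$, then $(M,g)$ is the unit round sphere by Toponogov's maximal diameter theorem \cite{Pet16}.

Conversely, on $\Sph^n$ let $T_\ell$ be the Chebyshev polynomial of degree $\ell$, and put
$$
u_\ell:=T_\ell\Big(\frac{1-\cos d}{\sin^2(r/2)}-1\Big).
$$
This is a polynomial of degree $\ell$ in $\cos d$, so $u_\ell\in E_{\le\lambda}$ with $\lambda^2=\ell(\ell+n-1)$. We have $|u_\ell|\le1$ on $B_r$, while
$$
u_\ell=\cosh\Big(2\ell\arccosh\frac{\sin(d/2)}{\sin(r/2)}\Big)\qquad\text{on }\{d\ge r\}.
$$
Integrating near the antipode of $x_0$ shows that $\Ksum(B_r)\ge2\log\cot\frac r4$. This completes the proof of (1).

To prove (2), rescale by $c=\pi/(2R)$. The new metric has $\max d=\pi/2$ and $\sec\ge-\nu^2$, where $\nu=\frac2\pi R\sqrt{\kappa_-}$. On $(0,\pi/2]$ we have $\ct_{-\nu^2}(\tau)\le\tau^{-1}+\nu$ and $\tau^{-1}\le\cot\tau+1$. Hence Proposition~\ref{p:sum} applies with $\beta=1+\nu$. By concavity of the sine, $\sin(\pi/4)/\sin(cr/2)\le R/r$. Therefore
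$$
\Ksum(B_r)\le\frac4\pi\,e^{12(1+\nu)}R\arccosh\frac Rr .
$$
Since $12\nu\le8R\sqrt{\kappa_-}$, this proves (2).\qed

\subsection{Proof of Theorem~\ref{t:ricci}}
We use the metrics $g_\eps$ of Proposition~\ref{p:ricci}. For these, $f(L)=a\sqrt{V(0)}\to\infty$ as $\eps\to0$, so the statement on the order of vanishing follows from Lemma~\ref{l:agmon}.

Next, note that $V\le\log(1/\rho)$ and $a\le4$. Consequently, the range $\frac14\le\rho\le\frac12$ corresponds to a $\tau$-interval of length at least $\frac15$, contained in $\{\tau>\frac12\}$, on which $f\le5$. Lemma~\ref{l:agmon} gives
$$
\Keig\big(B(x_0,\tfrac12)\big)\ge\frac15\Big(\frac{f(L)^2}{25}-1\Big)^{1/2},
$$
which exceeds $A$ when $\eps$ is small.\qed

\end{document}
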